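\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist{nosep}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}

\title{Steiner Triple Systems and Latin Squares\\ with Forbidden Triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that for all sufficiently large $n\equiv1,3\pmod 6$, every $3$-uniform hypergraph $H$ on $n$ vertices with minimum codegree
\[
\delta_2(H)\geq \frac{3n}{4}-2
\]
contains a spanning Steiner triple system. This settles a conjecture of Lee, with the optimal additive constant. We also determine the exact threshold in H\"aggkvist's problem on avoiding arrays: for large $n$, all $(m,m,m)$-arrays of order $n$ can be avoided by Latin squares if and only if $m\leq n/4$. Both thresholds come from a block construction in which a parity check forces a forbidden triple to be used.
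\end{abstract}

\section{Introduction}

A Steiner triple system of order $n$ is a family of triples from an $n$-set that covers every pair exactly once. It exists precisely when $n\equiv1,3\pmod6$. Dirac's theorem gives the minimum degree that forces a perfect matching in a graph, and Lee~\cite{Lee} asked the corresponding question one dimension up. Write $\delta_2(H)$ for the least number of edges of a $3$-uniform hypergraph $H$ through a pair of vertices. Lee conjectured that, for some constant $C$ and all large $n\equiv1,3\pmod 6$, the condition
\[
\delta_2(H)\geq \frac{3n}4+C
\]
forces a spanning Steiner triple system. A parity construction of his shows that $3/4$ cannot be lowered. (He also posed a stronger, rainbow version, which we do not consider.)

Lee reduced the asymptotic problem to its fractional relaxation and deduced that codegree $(0.879\ldots+o(1))n$ is enough. Zheng~\cite{Zheng} lowered this to $0.8579n$. Very recently, Delcourt, Lesgourgues and Postle~\cite{DLP} have taken up the problem in the setting of simplicial complexes, and we claim no priority for asymptotic or fractional statements about Steiner triple systems. Our concern is the exact threshold. Lee's reduction loses $\varepsilon n$ in the codegree, so it would not give the conjecture even with an optimal fractional bound.

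The partite form of the question is much older. An \emph{$(m,m,m)$-array} of order $n$ assigns to each cell of an $n\times n$ grid at most $m$ symbols from $[n]$, with no symbol assigned more than $m$ times in a row or column. It is \emph{avoidable} if some Latin square of order $n$ has no cell containing a symbol assigned to that cell. In 1989 H\"aggkvist~\cite{Haggkvist} conjectured that all such arrays are avoidable when $m\leq cn$, for some $c>0$. Andr\'en~\cite{Andren} and Andr\'en, Casselgren and \"Ohman~\cite{ACO} proved this with a small constant. An example of Pebody~\cite{CO} gives $c\leq1/3$. See~\cite{BDKOW} for a recent account.

Our starting point is Luria's construction of Latin squares with few transversals~\cite{Luria}. He perturbs a block square slightly and sums an identity over an unknown transversal. Almost every term can be evaluated, and the residue constrains the number of entries in one block. A Latin square or a Steiner triple system covers pairs as a transversal covers points, so here we may sum a \emph{quadratic} identity. Slightly unequal blocks indexed by $\F_2^2$ then leave a residue that forces a forbidden triple. For Steiner triple systems this recovers Lee's four-part example, whose part sizes we optimize.

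Most of the paper shows that nothing else can go wrong. We build a design with few forbidden triples and try to remove them by small trades. If some triple resists, then the forbidden set is close to the block construction, and resistant triples can be removed two at a time. Only their parity remains to be corrected.

\begin{theorem}\label{thm:main}
The following hold for all sufficiently large $n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n\equiv1,3\pmod6$, then every $3$-uniform hypergraph $H$ on $n$ vertices with $\delta_2(H)\geq 3n/4-2$ contains a spanning Steiner triple system. This fails for $\delta_2(H)\geq\lceil 3n/4\rceil-3$.
\item Every $(m,m,m)$-array of order $n$ with $m\leq n/4$ is avoidable. This fails for $m=\lfloor n/4\rfloor+1$.
\end{enumerate}
\end{theorem}

Several other ideas are borrowed. Removing conflicts by small trades is the strategy of~\cite{Andren,ACO}, and the random algebraic template that supplies our trades is due to Keevash~\cite{Keevash}. Like Delcourt and Postle~\cite{DP}, we approach fractional decompositions through linear programming duality.

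\section{The construction}

We treat the two problems together. In the \emph{Steiner case}, $n\equiv1,3\pmod6$ and $\Gamma=K_n$, whose vertex set we regard as a single part. In the \emph{Latin case}, $\Gamma=K_{n,n,n}$, whose parts are the rows, columns and symbols. A \emph{design} is a decomposition of $\Gamma$ into triangles, which we also call triples. A set $F$ of triples is \emph{$m$-sparse} if every edge of $\Gamma$ lies in at most $m$ of them.

Take $F$ to be the set of non-edges of $H$, or the set of entries of the array. Theorem~\ref{thm:main} then says that every $n/4$-sparse set is disjoint from some design, while some $(\lfloor n/4\rfloor+1)$-sparse set meets every design. We begin with the second assertion.

Given a labelling $\ell:V(\Gamma)\to\F_2^2$, define
\begin{equation}\label{eq:construction}
F_\ell=\{xyz:\ \ell(x)+\ell(y)+\ell(z)=0\}.
\end{equation}
The labels divide each part into four classes, and $F_\ell$ is $m$-sparse if no class has more than $m$ vertices. Let $n_0$ be the number of vertices labelled $0$, and let $e_\ell$ be the number of edges whose ends have equal labels. Let $d$ be the number of triples of a design through a vertex, so that $d=(n-1)/2$ in the Steiner case and $d=n$ in the Latin case.

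\begin{lemma}[The checksum]\label{lem:checksum}
Every design $L$ satisfies $|L\cap F_\ell|\equiv e_\ell+d(n_0+1)\pmod2$.
\end{lemma}

\begin{proof}
The indicator $\chi$ of $0\in\F_2^2$ is the quadratic polynomial $(1+a_1)(1+a_2)$. Its third differences vanish, so
\[
\chi(a+b+c)\equiv \chi(a+b)+\chi(b+c)+\chi(a+c)+\chi(a)+\chi(b)+\chi(c)+1\pmod 2.
\]
Apply this to the labels of each triple of $L$ and add. Each edge occurs once, each vertex occurs $d$ times, and $|L|\equiv d\pmod 2$.
\end{proof}

Put $m=\lfloor n/4\rfloor+1$. In the Steiner case let $n_a$ be the size of class $a$. Since $\binom n2\equiv d$, the lemma gives
\[
|L\cap F_\ell|\equiv\sum_{\{a,b\}}n_an_b+dn_0\pmod2,
\]
where the sum is over the six pairs of distinct labels. Listing $n_0$ first, use the sizes $(m-1,m,m,m)$ if $n=4m-1$. If $n=4m-3$, use $(m,m-1,m-1,m-1)$ for even $m$ and $(m-3,m,m,m)$ for odd $m$. Each choice makes the right-hand side odd.

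In the Latin case let $r_a,c_a,s_a$ be the class sizes in the three parts. Then
\[
|L\cap F_\ell|\equiv\sum_a(r_ac_a+c_as_a+s_ar_a)+n(r_0+c_0+s_0+1)\pmod 2.
\]
For odd $n$, take classes as equal as possible, with $r_a=c_a$ for all $a$ and with $s_0$ odd. For even $n$, use in each part the sizes $m,m,m-1,m-1$ or $m,m-1,m-1,m-2$, whichever add up to $n$. Exactly two of these sizes are odd. Give the odd classes the labels $0$ and $a$, with a different nonzero $a$ in each part. Again the right-hand side is odd.

For example, with $n=6$ we obtain the following $(2,2,2)$-array, in which $34$ stands for $\{3,4\}$ and $56$ for $\{5,6\}$:
\[
\begin{pmatrix}
1&56&34&34&2&2\\
34&2&1&1&56&56\\
56&1&2&2&34&34\\
56&1&2&2&34&34\\
2&34&56&56&1&1\\
2&34&56&56&1&1
\end{pmatrix}.
\]
Every Latin square of order $6$ conflicts with it in an odd number of cells.

This proves both negative statements in Theorem~\ref{thm:main}. From now on $F$ is an arbitrary $n/4$-sparse set.

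\section{Weights}

We also regard $F$ as a subset of the cube $\Omega=[n]^3$, whose coordinates we call row, column and symbol. In the Steiner case this subset consists of all orderings of the forbidden triples. Every axis-parallel line of $\Omega$ contains at most $n/4$ points of $F$. We write $\mu$ for the uniform probability measure on any power of $[n]$, and $T^\pm=\max(\pm T,0)$.

\begin{lemma}[The weights]\label{lem:weights}
There is a function $w$ on $\Omega$ with average $1$ on every line, such that $w=0$ on $F$ and $1/81\leq w\leq5$ outside $F$.
\end{lemma}

\begin{proof}
Consider a real function of the form $T(i,j,k)=f(i,j)+g(j,k)+h(i,k)$. Write $T=Y-X-W$, where
\[
Y=T^+,\qquad X=T^-\1_F,\qquad W=T^-\1_{\Omega\setminus F}.
\]
Let $b,a,\omega$ be the respective means of $Y,X,W$, and put $\tau=\E T=b-a-\omega$. It suffices to prove that
\begin{equation}\label{eq:dual}
\tau\geq \frac b{81}-5\omega
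\end{equation}
for all such $T$. Indeed, suppose that the box of functions obeying the required bounds misses the affine space of functions with all line averages $1$. A separating hyperplane gives a function $T$ of this form with $\E[wT]>\E T$ throughout the box. The minimum of $\E[wT]$ over the box is at most $b/81-5\omega$, contrary to~\eqref{eq:dual}.

Let $N=F\cap\{T<0\}$ and $\rho=\mu(N)\leq1/4$. Choose one of the three coordinates at random, and two independent uniform values $i,i'$ of it. A subscript $i$ or $i'$ denotes the corresponding slice, with remaining coordinates $(j,k)$. The difference of two slices of $T$ has the form
\[
T_i(j,k)-T_{i'}(j,k)=u(j)-v(k).
\]
For real $\theta$, put $U=\{u>\theta\}$, $V=\{v\leq\theta\}$, $x=\mu(U)$ and $y=\mu(V)$. Then
\begin{equation}\label{eq:layers}
\int\1_{U\times V}\,d\theta=(T_i-T_{i'})^+,\qquad
\int\1_{U^c\times V^c}\,d\theta=(T_{i'}-T_i)^+.
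\end{equation}
Let $\kappa_1$ and $\sigma_1$ be the measures of the parts of $U\times V$ inside and outside $N_{i'}$. Let $\kappa_2$ and $\sigma_2$ be the measures of the parts of $U^c\times V^c$ inside and outside $N_i$. Set
\[
\kappa=\kappa_1+\kappa_2,\qquad \sigma=\sigma_1+\sigma_2,\qquad e=x+y-1,\qquad \nu=\mu(N_i)-\mu(N_{i'}).
\]
We write $I[\,\cdot\,]$ for integration over $\theta$ followed by averaging over the coordinate, $i$ and $i'$. We prove three averaged estimates and one pointwise estimate.

\emph{The negative part.} We have $(T_i-T_{i'})^+\1_{N_{i'}}\geq X_{i'}\1_{N_i^c}-W_i\1_{N_{i'}}$. As $N$ occupies at most a quarter of each line, \eqref{eq:layers} gives $I[\kappa_1]\geq\frac34a-\frac14\omega$. The same holds for $\kappa_2$, so
\begin{equation}\label{eq:neg}
I[\kappa]\geq\tfrac32a-\tfrac12\omega.
\end{equation}

\emph{The positive part.} Let $\beta$ be the mean of $\min(Y(t),Y(t'))$, where $t,t'$ are independent uniform points on a uniformly random line of $\Omega$. For $A=(U\times V)\setminus N_{i'}$ we have
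\[
\int\1_A\,d\theta\leq Y_i-\min(Y_i,Y_{i'})+W_{i'}.
\]
Hence $I[\sigma_1]\leq b-\beta+\omega$. It also follows that any two cells $\xi,\xi'$ of the slice satisfy
\[
\int\1_A(\xi)\1_A(\xi')\,d\theta\leq\min(Y_i(\xi),Y_i(\xi'))+W_{i'}(\xi)+W_{i'}(\xi').
\]
Take $\xi,\xi'$ independently on a random line of the slice. By Cauchy--Schwarz, both lie in $A$ with probability at least $\frac12\sigma_1^2(1/x+1/y)\geq2\sigma_1^2/(x+y)$, where we read $0/0$ as $0$. Thus $I[2\sigma_1^2/(x+y)]\leq\beta+2\omega$. Both bounds hold for $\sigma_2$ as well, with $2-x-y$ in place of $x+y$. Since
\[
\sigma^2\leq\frac{2\sigma_1^2}{x+y}+\frac{2\sigma_2^2}{2-x-y},
\]
adding the four bounds cancels $\beta$ and gives
\begin{equation}\label{eq:pos}
I[\sigma+\sigma^2]\leq2b+6\omega.
\end{equation}

\emph{The slice averages.} Let $E_1,E_2,E_3$ be the operators that average over the three coordinates. Then $(1-E_1)(1-E_2)(1-E_3)T=0$, and taking the inner product with $\1_N$ yields
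\[
0=-a-\sum_p\E[T\,E_p\1_N]+\sum_{p<q}\E[T\,E_pE_q\1_N]-\rho\tau.
\]
Each term of the first sum is at least $-(a+\omega)/4$. The terms of the second sum are the averages of $(\E T_i)\mu(N_i)$ in the three directions. By~\eqref{eq:layers} we have $\int e\,d\theta=\E T_i-\E T_{i'}$, so the second sum equals $\frac32I[e\nu]+3\rho\tau$. Therefore
\begin{equation}\label{eq:slice}
\tfrac32I[e\nu]\geq\tfrac14a-\tfrac34\omega-2\rho\tau.
\end{equation}

\emph{The pointwise estimate.} We claim that
\begin{equation}\label{eq:point}
\sigma+\sigma^2\geq\tfrac{19}{16}\kappa+\tfrac32e\nu.
\end{equation}
By the symmetry between the two rectangles, we may assume $e\geq0$. Put $z=1-|x-y|$, so that $e\leq z\leq1$. Then
\[
\kappa_1\leq\frac{\min(x,y)}4=\frac{z+e}8,\qquad
\kappa_2\leq\frac{z-e}8,\qquad
\sigma=\frac{e^2+2z-z^2}2-\kappa,\qquad
\nu\leq\frac14-\kappa_1.
\]
In particular $\sigma\geq z/4$. The difference between the two sides of~\eqref{eq:point} is thus at least
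\[
\frac{e^2+2z-z^2}2+\frac{z^2}{16}-\frac{35}{16}\kappa-\frac32e\Big(\frac14-\kappa_1\Big).
\]
This expression decreases in $\kappa_1$ and in $\kappa_2$. At their upper bounds it equals
\[
\frac{(z-6e)^2+8e^2+(1-z)(29z-24e)}{64}\geq0,
\]
which proves the claim.

Now apply $I$ to~\eqref{eq:point} and insert \eqref{eq:neg}--\eqref{eq:slice}. We get $64b+235\omega\geq65a-64\rho\tau$, that is,
\[
(65+64\rho)\tau\geq b-300\omega.
\]
Since $65\leq65+64\rho\leq81$, this implies~\eqref{eq:dual}.
\end{proof}

\section{Trades and parity}

A \emph{trade} replaces a set of edge-disjoint \emph{old} triples by edge-disjoint \emph{new} triples that cover the same edges. We use two.

For $t=(r,c,s)$ and $t'=(r',c',s')$, the \emph{octahedron} $[t,t']$ has the eight faces $\{r,r'\}\times\{c,c'\}\times\{s,s'\}$. The faces with an even number of primes are old and the others are new. Let $O(t)$ be the set of $t'\in\Omega$ for which none of the six faces with one or two primes is in $F$. Choosing $r',c',s'$ in turn imposes one, two and three conditions, so
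\begin{equation}\label{eq:opposite}
\mu(O(t))\geq\frac34\cdot\frac12\cdot\frac14=\frac6{64}.
\end{equation}

The \emph{hexagonal trade} uses rows $x,y$, columns $c_1,c_2,c_3$ and symbols $s_1,s_2,s_3$. Its old triples are $(x,c_i,s_i)$ and $(y,c_i,s_{i+1})$, with indices modulo $3$. Its new triples are obtained by exchanging $x$ and $y$. We single out the disjoint old triples
\[
h_1=(x,c_1,s_1),\qquad h_2=(y,c_2,s_3).
\]

A \emph{repair} is one of the following trades, which remove one or two given triples, called the \emph{roots}.
\begin{enumerate}[label=(\Roman*)]
\item For a root $t$: the hexagonal trade with $h_1=t$.
\item For a root $t$: the trade $[t,h_1]$ followed by the hexagonal trade.
\item For roots $t_1,t_2$: the trades $[t_1,h_1]$ and $[t_2,h_2]$ followed by the hexagonal trade.
\end{enumerate}
A triple $h_i$ that is created and then removed counts as neither old nor new. The vertices outside the roots are \emph{free}. Their number $k$ is $5$ in (I) and $8$ in (II) and (III). A repair has at most ten old triples besides the roots, and each of these has at least two free vertices. When the free vertices are distinct and outside the roots, (III) is a trade even if $t_1$ and $t_2$ share a vertex, because $h_1$ and $h_2$ are disjoint.

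A choice of the free vertices in $[n]^k$ is \emph{valid} if no old or new triple other than the roots lies in $F$. Fix a small constant $\gamma>0$. A triple, or a pair of triples, is \emph{removable} if one of its repairs has at least $\gamma n^k$ valid choices. A triple of $F$ that is not removable is \emph{stuck}. In the Steiner case, we apply these terms to an unordered triple by listing its vertices in increasing order.

\begin{lemma}[Stuck triples cancel]\label{lem:pairs}
If $\gamma$ is a sufficiently small absolute constant, then every pair of stuck triples is removable.
\end{lemma}

\begin{proof}
In this proof $o(1)$ tends to zero with $\gamma$, uniformly in $n$ and $F$. We write $A\approx B$ if $\mu(A\triangle B)=o(1)$.

Let $F_x$ be the set of pairs $(c,s)$ with $(x,c,s)\in F$. Let $G_{xy}$ be the bipartite graph of column--symbol pairs outside $F_x\cup F_y$. Its minimum degree is at least $n/2$. Let $p_{xy}(c,s)$ be $n^{-4}$ times the number of walks of length five from $c$ to $s$ in $G_{xy}$. The proportion of valid choices in (I) for the root $t=(x,c,s)$ is
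\[
\pi(t)=\E_y\big[\1_{\{(y,c,s)\notin F\}}\,p_{xy}(c,s)\big].
\]
Let $U$ and $V$ be the neighbourhoods of $s$ and $c$ in $G_{xy}$. Counting closed walks of length four between $U$ and $V$ by Cauchy--Schwarz gives
\begin{equation}\label{eq:walks}
p_{xy}(c,s)\geq\mu\big(G_{xy}\cap(U\times V)\big)^4.
\end{equation}
Averaging over $y$ and using convexity, we get
\begin{equation}\label{eq:oct}
\pi(t)\geq\mu(O(t)\setminus F)^4.
\end{equation}

Write $x\perp y$ if $p_{xy}(c,s)\leq\gamma^{1/4}$ for some $c,s$. In that case $G_{xy}$ has measure $o(1)$ in $U\times V$ by~\eqref{eq:walks}. The minimum degree then forces $\mu(U),\mu(V)=1/2+o(1)$, and forces $G_{xy}$ to contain almost all of $U\times V^c$ and $U^c\times V$. The walks that pass through $V,U^c,V^c,U$ in this order now show that $G_{xy}$ has measure $o(1)$ in $U^c\times V^c$. Thus $x\perp y$ implies
\begin{equation}\label{eq:cut}
F_x\cup F_y\approx(U\times V)\cup(U^c\times V^c).
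\end{equation}
In particular, $F_x$ and $F_y$ have measure $1/4-o(1)$ and $F_x\cap F_y\approx\emptyset$.

Call a row $x$ \emph{rich} if $x\perp y$ for a set of rows $y$ of measure at least $3/4-\gamma^{1/4}$. By Markov's inequality, the row of any triple with $\pi\leq\sqrt\gamma$ is rich. Let $t=(x_1,c,s)$ be stuck, and let $A=\{y:(y,c,s)\notin F\}$. Then $x_1$ is rich, and $x_1\perp y$ for almost all $y\in A$. The set $O(t)$ contains at least an eighth of the triples in each row of $A$, and the failure of (II) says that
\[
\E_{t'}\big[\1_{O(t)}(t')\,\pi(t')\big]<\gamma.
\]
So the rows of $A$ that are not rich have measure at most $8\sqrt\gamma$. We can therefore choose rich rows $x_2,x_3,x_4$ in turn such that $x_i\perp x_j$ whenever $1\le i<j\le 4$. The available sets have measures at least $3/4-o(1)$, $1/2-o(1)$ and $1/4-o(1)$.

The sets $F_{x_1},\dots,F_{x_4}$ almost partition $[n]^2$. Apply~\eqref{eq:cut} to $x_1,x_2$ and to $x_1,x_3$. Label each column by its membership in the two sets $U$, and each symbol by its membership in the two sets $V$. This gives labels in $\F_2^2=\{a_1,\dots,a_4\}$ with
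\[
F_{x_i}\approx\{(c,s):\ell(c)+\ell(s)=a_i\}.
\]
Some column class has measure at least $1/4$, so sparsity bounds the measure of every symbol class by $1/4+o(1)$. The same holds for column classes.

No row $y$ has $y\perp x_i$ for all four $i$, since $F_y$ would have measure both $1/4-o(1)$ and $o(1)$. Set $\ell(y)=a_i$ for some $i$ with $y\not\perp x_i$. As the $x_i$ are rich, each row class has measure $1/4+o(1)$, and $i$ is unique for almost every $y$. When it is unique, $F_y\approx F_{x_i}$. We conclude that $F\approx F_\ell$, where $F_\ell\subseteq\Omega$ is the set of triples with label sum zero. It consists of sixteen blocks, each of measure $1/64+o(1)$.

Now let $t_1,t_2$ be stuck. Let $\cB_i$ be the set of blocks of $F_\ell$ that meet $O(t_i)$ in measure at least $1/2000$. By~\eqref{eq:opposite} and~\eqref{eq:oct}, $|\cB_i|\geq6$. We claim that there are distinct blocks $B_1\in\cB_1$ and $B_2\in\cB_2$ with the same column label or the same symbol label. Suppose not, and arrange the blocks in a $4\times4$ grid according to these two labels. If $|\cB_1\cap\cB_2|=j$, then $\cB_1\setminus\cB_2$ and $\cB_2\setminus\cB_1$ lie in a $(4-j)\times(4-j)$ subgrid and share no line of it. One of the sets $\cB_i$ then has at most $j+(4-j)^2/4\leq4$ members, a contradiction.

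The row labels of $B_1$ and $B_2$ differ by some $a\neq0$, and their labels agree modulo $a$ in every coordinate. Fix $b\notin\{0,a\}$. In repair (III), choose
\[
h_i\in O(t_i)\cap B_i,\qquad \ell(c_3)=\ell(c_1)+b,\qquad \ell(s_2)=\ell(s_1)+b.
\]
These choices have measure at least $2000^{-2}/16-o(1)$. Each of the other ten triples of the hexagonal trade has label sum $a$, $b$ or $a+b$, and so lies outside $F_\ell$. Since $F\approx F_\ell$, the invalid choices among these have measure $o(1)$. For small $\gamma$, at least $\gamma n^8$ valid choices remain.
\end{proof}

Thus only the parity of the number of stuck triples matters. In the construction~\eqref{eq:construction}, the checksum fixes the parity of the number of forbidden triples. The next lemma shows that for an $n/4$-sparse set, either the parity can be changed or the blocks have equal sizes and cause no difficulty.

\begin{lemma}[The dichotomy]\label{lem:dichotomy}
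Let $n$ be large and let $Z\subseteq F$ be a nonempty set of triangles of $\Gamma$. Either some octahedron on six distinct vertices of $\Gamma$ has an odd number of faces in $Z$, or some design is disjoint from $F$.
\end{lemma}

\begin{proof}
Suppose that every octahedron has an even number of faces in $Z$. Write $Z(x,y)=\{z:xyz\in Z\}$. Call two vertices in the same part \emph{twins} if exchanging them preserves $Z$. This is an equivalence relation.

Let $x,x'$ be in the same part and not twins. Let $y$ range over a fixed second part, or over all other vertices in the Steiner case, and put
\[
D(y)=\big(Z(x,y)\triangle Z(x',y)\big)\setminus\{x,x'\}.
\]
These sets have size at most $n/2$. By our assumption, $D(y)$ and $D(y')$ are equal or complementary outside $\{x,x',y,y'\}$. Some vertex $z$ lies in some $D(y)$, and it lies in $D(y')$ for at most $n/2$ vertices $y'$. So a complementary pair exists, and hence every $D(y)$ has size $n/2-O(1)$. It follows that for every $y$, the sets $Z(x,y)$ and $Z(x',y)$ have size $n/4-O(1)$ and share $O(1)$ vertices. Each part therefore has at most four twin classes.

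If $xyz\in Z$, then $Z(y,z)$ contains the twin class of $x$, except possibly $y$ and $z$. This class thus has size at most $n/4+2$. As $Z\neq\emptyset$, every part has at least two classes, and the previous paragraph applies to every vertex $x$. Let $A$ be the class of $x$. There is a triple $xyz\in Z$ with $y,z\notin A$. This is immediate in the Latin case. In the Steiner case, $x$ lies in $n^2/8-O(n)$ triples of $Z$, and at most $|A|n/4\leq n^2/16+O(n)$ of them meet $A$ again. Hence $|A|\leq n/4$.

Every part now consists of four classes of size exactly $n/4$. So $n$ is even and we are in the Latin case. Every line of $\Omega$ meets $Z$ in exactly one full class. Hence $F=Z$, and $F$ is the blow-up of a Latin square of order $4$. Permute the four symbols of that square cyclically and take its direct product with any Latin square of order $n/4$. The result avoids $F$.
\end{proof}

\section{Avoiding the forbidden triples}

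In this section asymptotic notation refers to $n\to\infty$. We use two known results. The first is the case of triangles in Keevash's decomposition theorems~\cite[Theorems~1.5 and~1.7]{KeevashII}. The divisibility and balance conditions of those theorems hold for $\Gamma$ and survive the deletion of a triangle.

\begin{theorem}\label{thm:keevash}
There is an integer $h$ with the following property. Let $G$ be obtained from $\Gamma$ by deleting edge-disjoint triangles, and let $\alpha=\alpha(n)$ be bounded away from zero. Suppose that $G$ is \emph{$\alpha$-typical}: every set $A$ of at most $h$ vertices has $(1+o(1))\alpha^{|A|}n$ common neighbours in each part (in the Latin case, each part disjoint from $A$). Then $G$ has a triangle decomposition for large $n$.
\end{theorem}

The second follows from the matching theorem of Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}. One applies it to the linear hypergraph whose vertices are the edges of $G$ and whose edges are the triangles in $\cH$, with one weight function for each vertex of $G$ that counts the triangles through it.

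\begin{theorem}\label{thm:nibble}
Let $G\subseteq\Gamma$ have minimum degree $\Omega(n)$. Let $\cH$ be a set of triangles of $G$ such that every edge lies in $(1+o(1))D$ of them, where $D=\Theta(n)$. Then some edge-disjoint triangles of $\cH$ cover all but $o(n)$ edges at every vertex.
\end{theorem}

We also use the bounded differences inequality, both for independent variables and for random permutations~\cite{McDiarmid}.

\medskip\noindent\textbf{The template.}
Take $w$ from Lemma~\ref{lem:weights}. In the Steiner case, average it over the permutations of the coordinates. Form $\cH$ by including each triangle $t$ of $\Gamma$ independently with probability $w(t)/5$. Then $\cH\cap F=\emptyset$, and with high probability every edge lies in $(1+o(1))n/5$ triples of $\cH$.

Choose $Q=2^q-1$ between $3n$ and $6n$, and a uniformly random injection $\phi:V(\Gamma)\to\F_2^q\setminus\{0\}$. The \emph{template} is the edge-disjoint family
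\[
M=\{xyz\in\cH:\ \phi(x)+\phi(y)+\phi(z)=0\}.
\]
Let $G$ be the graph of edges not covered by $M$, and put $\lambda=1-n/(5Q)$.

The template will supply the old triples of our repairs. An \emph{extended repair} is a valid repair together with, for each old triple $u=(x,y,z)$ that is not a root, a triple $(x^*,y^*,z^*)\in O(u)\setminus F$. We require all free and starred vertices to be distinct and outside the roots. The \emph{supports} of $u$ are
\[
x^*yz,\qquad xy^*z,\qquad xyz^*,\qquad x^*y^*z^*.
\]
They can be traded for $u$ and three other triples outside $F$. An extended repair is \emph{ready} if all its supports lie in $M$. In that case
\begin{equation}\label{eq:stars}
\phi(x^*)=\phi(y)+\phi(z),\qquad \phi(y^*)=\phi(x)+\phi(z),\qquad \phi(z^*)=\phi(x)+\phi(y),
\end{equation}
so a ready repair is determined by its roots and its $k$ free vertices.

\begin{lemma}[The template]\label{lem:template}
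There are a constant $\gamma'>0$ and a choice of $\cH$ and $\phi$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every removable triangle, and every removable pair of edge-disjoint triangles, has at least $\gamma'n^k$ ready repairs of one kind;
\item $G$ is $\lambda$-typical;
\item every edge of $\Gamma$ lies in $(1+o(1))\lambda^2n/5$ triples of $\cH$ whose other two edges are in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=\gamma/20$, and call $u\in\Omega\setminus F$ \emph{poor} if $\mu(O(u)\setminus F)<(\zeta/2)^4$. We claim that each slice of $\Omega$ has fewer than $\zeta n^2$ poor triples. Suppose that this fails for the slice $x$. The triples $(x^*,y,z)\notin F$ with $(x,y,z)$ poor then form a set $J$ of measure at least $3\zeta/4$. By Cauchy--Schwarz, at least $(3\zeta/4)^4n^5$ tuples satisfy $\{x^*\}\times\{y,y^*\}\times\{z,z^*\}\subseteq J$. So some poor $u=(x,y,z)$ has $\mu(O(u)\setminus F)\geq(3\zeta/4)^4$, a contradiction.

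Fix removable roots. Every old triple other than a root has two free vertices, so at least $\gamma n^k/2$ valid choices make none of these triples poor. Hence there are $\Omega(n^{k+j})$ extended repairs, where $j\leq30$ is the number of starred vertices. Each has all its supports in $\cH$ with probability at least $405^{-40}$. A triple with one root vertex is a support in $O(n^{k+j-2})$ extended repairs, and a triple with none is a support in $O(n^{k+j-3})$. By bounded differences and a union bound over the roots, we may fix $\cH$, with the edge counts noted above, so that all removable roots have $\Omega(n^{k+j})$ extended repairs supported in $\cH$.

Now condition on the values of $\phi$ on the roots. In a given extended repair, the right-hand sides of~\eqref{eq:stars} are sums along distinct edges, each with a free end. With probability $1-o(1)$ they are distinct from each other and from the values of $\phi$ on the unstarred vertices. So the repair is ready with probability $(1+o(1))Q^{-j}$, and we expect $\Omega(n^k)$ ready repairs.

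View $\phi$ as a random bijection by adding dummy vertices. By~\eqref{eq:stars}, a vertex outside the roots lies in $O(n^{k-1})$ ready repairs. A transposition therefore changes their number by $O(n^{k-1})$, and this number is at least half its mean with probability $1-e^{-\Omega(n)}$. A union bound gives (i).

For (ii) and (iii), let $A$ be a set of bounded size, and let $B$ be a set of common neighbours of $A$ in $\Gamma$. Condition on $\phi|_A$. For $v\in B$, the values $\phi(a)+\phi(v)$ with $a\in A$ are distinct and nonzero, and with probability $1-o(1)$ they avoid $\phi(A\cup\{v\})$. The edge $av$ is covered by $M$ exactly when $\phi(a)+\phi(v)$ is assigned to one of the $(1+o(1))n/5$ vertices that complete $av$ in $\cH$. Hence $v$ is joined in $G$ to all of $A$ with probability $\lambda^{|A|}+o(1)$. A transposition changes the number of such $v$ by $O(1)$. This number is therefore $\lambda^{|A|}|B|+o(n)$ with probability $1-e^{-\Omega(n^{1/3})}$. Statements (ii) and (iii) involve only polynomially many pairs $(A,B)$.
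\end{proof}

\medskip\noindent\textbf{A design with few forbidden triples.}
Let $Z$ be the set of stuck triples. If $Z\neq\emptyset$, then by Lemma~\ref{lem:dichotomy} we may assume that some octahedron has an odd number of faces in $Z$. Let $P_0$ be its four old faces. If $Z=\emptyset$, let $P_0=\emptyset$. Delete from $M$ the at most twelve triples that share an edge with $P_0$, and call them \emph{used}. Redefine $G$ as the graph of edges not covered by $M\cup P_0$. This changes $O(1)$ edges, so (ii) and (iii) still hold.

Fix $p>0$ sufficiently small in terms of $\gamma'$, and form $G_0$ by keeping each edge of $G$ independently with probability $p$. By Chernoff's bound we may assume that $G_0$ is $p\lambda$-typical, and that every edge of $G-G_0$ lies in $(1+o(1))(1-p)^2\lambda^2n/5$ triples of $\cH$ inside $G-G_0$.

Apply Theorem~\ref{thm:nibble} to $G-G_0$. The edges that remain uncovered, together with $G_0$, still form a $p\lambda$-typical graph. By Theorem~\ref{thm:keevash} this graph has a triangle decomposition $P$. Together with $M$, $P_0$ and the triangles from Theorem~\ref{thm:nibble}, it gives a design $L$.

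All forbidden triples of $L$ lie in $P\cup P_0$, and every vertex is in at most $pn$ triples of $P\cup P_0$. If $|L\cap Z|$ is odd, replace $P_0$ by the other four faces of its octahedron. Now $|L\cap Z|$ is even.

\medskip\noindent\textbf{The repairs.}
Divide the stuck triples of $L$ into pairs, and take its other forbidden triples singly. This gives at most $pn^2$ \emph{tasks}, and by Lemma~\ref{lem:pairs} each of them is removable.

We choose a ready repair for each task in turn and mark its supports as used. Call a vertex \emph{heavy} once it lies in at least $\sqrt p\,n$ chosen repairs. We require that no support is already used and that no free or starred vertex is heavy. An extended repair has at most $44$ vertices, and a vertex is in the roots of at most $pn$ tasks. So at every stage there are $O(\sqrt p\,n)$ heavy vertices, and every vertex lies in $O(\sqrt p\,n)$ used triples, with absolute implied constants.

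Consider an old triple $u=xyz$ that is not a root, with its vertices named so that $y$ and $z$ are free. Fix all free vertices except $z$. By~\eqref{eq:stars}, this fixes $x$, $y$ and $z^*$, while each of $z$, $x^*$ and $y^*$ determines the other two. The supports $x^*yz$, $xy^*z$ and $x^*y^*z^*$ each contain a vertex from both groups. Hence only $O(\sqrt p\,n)$ values of $z$ make one of these supports used, or one of $z,x^*,y^*$ heavy. Exchanging the roles of $y$ and $z$ deals with $xyz^*$ and $z^*$. Any other free vertex also has only $O(\sqrt p\,n)$ heavy values.

Our requirements therefore exclude $O(\sqrt p\,n^k)$ ready repairs. For small $p$ this is less than $\gamma'n^k$, so every task receives a repair.

Finally, we carry out the repairs one at a time. Trading the supports brings all the old triples of a repair into the design, and we then replace these by its new triples. Of the triples originally in $L$, this removes only the roots and supports of that repair, so the later repairs remain available. Every triple introduced lies outside $F$. After the last repair the design is disjoint from $F$, which completes the proof of Theorem~\ref{thm:main}.

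\end{document}
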